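\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mf}{\mathcal M}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathrm K}
\newcommand{\Sc}{\mathrm R}
\newcommand{\ee}{\mathrm e}
\newcommand{\df}{\mathrm d}
\newcommand{\dmu}{\,\mathrm d\mu}
\DeclareMathOperator{\Vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}

\title{\sc ricci flows with prescribed bursts of\\ unbounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
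Giesen and Topping found complete Ricci flows on surfaces whose curvature is bounded at first, unbounded throughout some later interval, and eventually bounded again. We determine all the ways in which this can happen. On any noncompact Riemann surface, a subset of $[0,\infty)$ is the set of times of unbounded curvature of some complete immortal Ricci flow if and only if it is closed.

This follows from an estimate valid for every instantaneously complete Ricci flow on a surface not covered by the sphere. Up to universal factors, $1+t\sup|\K_{g(t)}|$ equals $N(t)^2$, where $N(t)$ is defined explicitly by the areas of discs in the \emph{initial} metric. We also deduce that the curvature grows at least like $(t-t_0)^{-2}$ on both sides of any time $t_0>0$ of unbounded curvature, that this rate is attained, and that every time profile allowed by the estimate occurs.
\end{abstract}

\section{Introduction}

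The Ricci flow of Hamilton \cite{Ham82} and Shi \cite{Shi89} starts from a complete metric of bounded curvature and runs until the curvature bound is lost. On surfaces, the work of Giesen and Topping removes both restrictions. Throughout this paper, surfaces are connected and their universal cover is conformally the unit disc $\D$ or the plane $\C$. We write $\D_r=\{|z|<r\}$, and $\K$ for the Gauss curvature.

\begin{thm}[{From \cite[Theorem 1.3]{GT11} and \cite[Theorem 1.1]{Top15}}]
\label{thm:exist}
Let $(\Mf,g_0)$ be a smooth Riemannian surface as above. Put $T=\frac1{4\pi}\Vol_{g_0}\Mf$ if $\Mf$ is conformally $\C$, and $T=\infty$ otherwise. There is a unique smooth Ricci flow $(g(t))_{t\in[0,T)}$ with $g(0)=g_0$ that is complete for $t>0$. If $T<\infty$, then $\Vol_{g(t)}\Mf=4\pi(T-t)$. The flow is maximally stretched: a conformal Ricci flow on $\Mf$ that lies below it at one time does so at all later times.
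\end{thm}

\begin{thm}[{From \cite[Theorem 1.3]{GT11}}]
\label{thm:geom}
If $g_0$ is conformal to a complete hyperbolic metric $H$ and bounded above by a multiple of $H$, then $\frac1{2t}g(t)\to H$ in $\mathrm C^k(\Mf,H)$ as $t\to\infty$, for every $k$.
\end{thm}

We are interested in the set of \emph{burst times}
\[
S(g):=\Bigl\{t\in[0,T):\ \sup_\Mf|\K_{g(t)}|=\infty\Bigr\}.
\]
Giesen and Topping showed in \cite{GT13} that it can be all of $[0,\infty)$. The main theorem of their paper \cite{GT16} gives complete flows on $\D$ and on $\C$ with
\[
\bigl(t_1,t_1+\tfrac1{100}\bigr)\subset S(g)\subset[1,4)
\]
for some $t_1$, and the flow on $\D$ converges as in Theorem \ref{thm:geom}. They suggested that with much more technical work their method should prescribe $S(g)$ to be a very general set. Four-dimensional flows that develop unbounded curvature were found by Cabezas-Rivas and Wilking \cite{CW15}. Our first theorem identifies exactly which sets occur on surfaces.

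\begin{thm}
\label{thm:closed}
\leavevmode
\begin{enumerate}
\item[(i)] For every flow from Theorem \ref{thm:exist} with $g_0$ complete, $S(g)$ is closed in $[0,T)$.
\item[(ii)] For every noncompact Riemann surface $\Mf$ and every closed set $S\subset[0,\infty)$, there is a smooth, complete, conformal Ricci flow $(g(t))_{t\in[0,\infty)}$ on $\Mf$ with $S(g)=S$.
\item[(iii)] If $\Mf=\D$ and $S$ is compact, then the flow in (ii) can be chosen so that $\frac1{2t}g(t)$ converges to the Poincar\'e metric $H$ in $\mathrm C^k(\D,H)$ as $t\to\infty$, for every $k$.
\end{enumerate}
\end{thm}

Thus the curvature can be unbounded at a single instant, or exactly on a Cantor set, but never exactly on $[1,2)$.

Both the restriction and the examples come from one principle: the size of the curvature at time $t$ can be read off from the initial metric. What matters is how well a piece of area $4\pi t$ is conformally separated from the rest of the area.

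\begin{defn}
\label{def:N}
A real number $n\ge1$ is \emph{admissible} for $g_0$ at time $t>0$ if there are a conformal covering map $\Pi$ from $\D$ or $\C$ onto $\Mf$, and a disc $\D_r$ compactly contained in its domain, such that
\begin{equation}
\label{eq:adm}
4\pi t\,\ee^{-1/n}\ \le\ \Vol_{\Pi^*g_0}\D_{\ee^{-n}r}\ \le\ \Vol_{\Pi^*g_0}\D_{r}\ \le\ 4\pi t\,\ee^{1/n}.
\end{equation}
The \emph{concentration} $N(t)\in[1,\infty]$ is the supremum of the admissible numbers, or $1$ if there are none.
\end{defn}

\begin{thm}
\label{thm:formula}
There is a universal constant $C_0$ such that every flow from Theorem \ref{thm:exist} satisfies
\begin{equation}
\label{eq:formula}
C_0^{-1}N(t)^2\ \le\ 1+t\sup_\Mf|\K_{g(t)}|\ \le\ C_0\,N(t)^2
\qquad\text{for all }t\in(0,T).
\end{equation}
In particular, $t\in(0,T)$ is a burst time if and only if $N(t)=\infty$.
\end{thm}

Here $g_0$ may be incomplete, and nothing is assumed about its curvature or injectivity radius.

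If $n$ is admissible at time $t$, then every $n'\ge1$ with $\frac1{n'}\ge\frac1n+|\log\frac t{t'}|$ is admissible at time $t'$, using the same $\Pi$ and $r$. Therefore
\begin{equation}
\label{eq:lip}
\Bigl|\frac1{N(t)}-\frac1{N(t')}\Bigr|\le\Bigl|\log\frac t{t'}\Bigr|.
\end{equation}
Together with \eqref{eq:formula}, this limits how quickly a burst can arrive or die away.

\begin{cor}
\label{cor:rate}
There is a universal $c>0$ such that if $t_0>0$ is a burst time of a flow from Theorem \ref{thm:exist}, then
\[
\sup_\Mf\K_{g(t)}\ge\frac{c\,t_0}{(t-t_0)^2}
\qquad\text{for all $t<T$ with }0<|t-t_0|\le c\,t_0.
\]
\end{cor}

The next theorem says that, up to universal factors, \eqref{eq:lip} is the only constraint.

\begin{thm}
\label{thm:profile}
Let $\beta:(0,\infty)\to[0,1]$ satisfy $|\beta(t)-\beta(t')|\le|\log\frac t{t'}|$. On every noncompact Riemann surface there is a smooth, complete, conformal Ricci flow $(g(t))_{t\in[0,\infty)}$ with
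\[
C^{-1}\beta(t)^{-2}\le t\sup_\Mf|\K_{g(t)}|\le C\beta(t)^{-2}
\qquad\text{for all }t>0,
\]
where $C$ is universal and $0^{-2}=\infty$.
\end{thm}

The choice $\beta(t)=\min\{1,|\log\frac t{t_0}|\}$ shows that the rate in Corollary \ref{cor:rate} is sharp on both sides of $t_0$.

The inverse square rate was known in two special situations. Daskalopoulos and Hamilton \cite{DH04} proved it at the extinction time of a class of finite-area flows on $\C$. Topping and Yin \cite{TY20} proved it at the initial time of the contracting cusp flow. The role of the area $4\pi t$ is also known: a point mass drains away at the rate $4\pi$ \cite{Vaz07}, and Topping and Yin \cite{TY17} bounded the conformal factor in a disc once $4\pi t$ exceeds its initial area by a definite factor. That estimate led to their theory of flows from measures \cite{TY24}. These are the closest predecessors of Theorem \ref{thm:formula} that we know. We are not aware of an earlier two-sided curvature estimate for general initial data, or of an earlier proof of any part of Theorem \ref{thm:closed}.

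\begin{rmk}
Products with Euclidean space show that every closed subset of $[0,\infty)$ is the set of burst times of a complete Ricci flow in every dimension at least two. We make no claim about the analogue of Theorem \ref{thm:closed}(i) in higher dimensions.
\end{rmk}

\section{Strategy of the proof}

The picture to keep in mind is the lollipop of \cite{GT16}. A region attached to the rest of the surface by a thin neck loses area at a rate close to $4\pi$. When this area runs out, the neck is left with a small cap. If this happens at time $1$ and the neck has width $\frac1n$, then the cap has curvature of order $n^2$. A unit length of the neck has area of order $\frac1n$ and conformal length of order $n$, which explains \eqref{eq:adm}. Our task is to prove that this mechanism always operates, and that no other mechanism exists.

In Section \ref{sec:construction} we build metrics with prescribed concentration. No evolution is involved there.

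In Section \ref{sec:curv} we show that at time $1$ the curvature at a point is controlled by the \emph{square} of the average of $1+|\K|$ over a surrounding ball. The average is in turn controlled by the \emph{square root} of $1+\sup|\K|$. The exponents match, so nothing is lost by working with averages. The first estimate also holds slightly backwards in time.

Section \ref{sec:area} contains two estimates for the movement of area. In Section \ref{sec:large} we prove Theorem \ref{thm:formula}. If the average curvature is large, then the Gauss--Bonnet theorem forces a geodesic ball to be a long thin disc, and we follow the area of this disc back to time zero. Conversely, if the initial area is concentrated, then shortly before time $1$ a thin region is still losing area at a definite rate, which requires large curvature. The remaining results are deduced in Section \ref{sec:unbounded}.

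The letters $c$ and $C$ denote positive universal constants that may change from line to line. By Chen's Theorem \ref{thm:chen}, every flow from Theorem \ref{thm:exist} satisfies
\begin{equation}
\label{eq:chen}
\K_{g(t)}\ge-\frac1{2t},
\qquad\text{and hence}\qquad
g(t)\ge\frac t{t'}\,g(t')\quad\text{for }0<t\le t'.
\end{equation}
On a complete surface with $\K\ge-1$, we use without comment the Laplacian comparison $\Delta d\le\coth d$ for distance functions. We also use that, by Bishop--Gromov, concentric balls with radii in $[\frac14,6]$ have comparable areas.

\section{Construction}
\label{sec:construction}

As in \cite{GT16}, we place infinitely many building blocks on one surface. Each of ours is simply a small bump in the conformal factor.

\begin{prop}[\textsf{Prescribed concentration}]
\label{prop:construction}
Let $\Mf$ be a noncompact Riemann surface, let $(a_j,n_j)_{j\in\mathbb N}$ be a sequence in $(0,\infty)\times[1,\infty)$, and put
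\[
\delta(t):=\min\Bigl\{1,\ \inf_j\Bigl(\frac1{n_j}+\Bigl|\log\frac t{a_j}\Bigr|\Bigr)\Bigr\}.
\]
Then $\Mf$ carries a smooth, complete, conformal metric $g_0$ with $T=\infty$ and
\[
c\,\delta(t)\le\frac1{N(t)}\le\delta(t)\qquad\text{for all }t>0.
\]
If $\Mf=\D$ and $(a_j)$ is bounded, then the $H$-balls of radius $1$ have uniformly bounded $g_0$-area.
\end{prop}

\begin{proof}
Lifting to a cover does not change $N$. We may therefore assume that $\Mf$ carries a complete conformal metric $h$ that is either hyperbolic or the flat metric of $\C/2\mathbb Z$. We will have $g_0\ge h$, so $g_0$ is complete, and in the flat case its lift to $\C$ has infinite area. In this proof, balls, distances and injectivity radii refer to $h$.

Choose points $p_j\in\Mf$ at mutual distance at least $4$, and set
\[
r_j:=\min\bigl\{1,\inj(p_j),\sqrt{a_j}\bigr\},\qquad
\varepsilon_j:=\ee^{-3n_j}r_j.
\]
Fix a smooth nonincreasing function $\psi$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Let $b_j$ be the multiple of $\psi(\dist(p_j,\cdot)/\varepsilon_j)$ with $\int b_j\dmu_h=4\pi a_j$, and define
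\[
g_0:=\Bigl(1+\sum_jb_j\Bigr)h.
\]
A unit ball meets at most one bump, which gives the last assertion.

\emph{Lower bound for $N$.} Choose $\Pi$ with $\Pi(0)=p_j$, and choose $r$ so that $\D_{\ee^{-n_j}r}$ has $h$-radius $\varepsilon_j$. Then $\D_r$ has $h$-radius at most $2\ee^{n_j}\varepsilon_j\le\ee^{-n_j}r_j$. So it projects injectively, meets only the $j$th bump, and has $h$-area at most $4\ee^{-2n_j}a_j\le4\pi a_j/n_j$. Hence $n_j$ is admissible at time $a_j$, and \eqref{eq:lip} gives $1/N\le\delta$.

\emph{Upper bound for $N$.} Let $n$ be admissible at time $t$. We must show that $\delta(t)\le C/n$, and may assume that $n$ exceeds a large universal constant. In the universal cover, the inner disc in \eqref{eq:adm} is a ball $\B(0;\rho)$, and the outer disc contains $\B(0;\ee^n\rho)$. (In the hyperbolic case, use the convexity of $\operatorname{artanh}$.) The annulus $\mathcal A$ between the two discs satisfies
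\begin{equation}
\label{eq:annulus}
\Vol_h\mathcal A\le\Vol_{g_0}\mathcal A\le\frac{30\,t}n.
\end{equation}
This gives $\ee^n\rho\le\sqrt t$, and also $\Vol_h\B(0;\rho)\le30t/n$. The bumps therefore contribute at least $4\pi t(1-C/n)$ to the area of $\B(0;\rho)$.

Put $y=\Pi(0)$ and $\iota=\inj(y)$. We claim that
\begin{equation}
\label{eq:room}
\ee^n\rho\le4\min\{1,\iota,\sqrt t\}.
\end{equation}
If $\iota<\infty$, then some deck transformation $\gamma$ moves $0$ a distance $2\iota$. The points $\gamma^k(0)$ leave every compact set, so one of them is at a distance in $[2\rho,2\rho+2\iota]$ from $0$. The corresponding translate of $\B(0;\rho)$ is disjoint from $\B(0;\rho)$ and has the same area. By \eqref{eq:annulus} it cannot lie in $\mathcal A$. Thus $\ee^n\rho\le3\rho+2\iota$, and so $\ee^n\rho\le4\iota$. In the flat case $\iota=1$, while in the hyperbolic case $\rho\le2\operatorname{artanh}\ee^{-n}\le4\ee^{-n}$. This proves \eqref{eq:room}.

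It follows that $\B(0;30\rho)$ lies in the outer disc and projects injectively, and that $\B(y;\rho)$ meets the support of exactly one $b_j$.

Next we claim that $\varepsilon_j\le10\rho$. Suppose not, and choose $y'$ at distance $2\rho$ from $y$. If $\dist(y,p_j)\ge2\rho$, we take $y'$ on a minimising geodesic from $y$ to $p_j$. Otherwise any choice has $\B(y';\rho)\subset\B(p_j;\varepsilon_j/2)$. In both cases,
\[
\inf_{\B(y';\rho)}b_j\ge\sup_{\B(y;\rho)}b_j.
\]
The two balls are disjoint and have equal $h$-area. Hence $\Vol_{g_0}\mathcal A\ge4\pi t(1-C/n)$, contradicting \eqref{eq:annulus}.

The support of $b_j$ therefore lies in $\B(y;22\rho)$, and
\[
4\pi t(1-C/n)\le4\pi a_j\le4\pi t\,\ee^{1/n}.
\]
Thus $|\log(t/a_j)|\le C/n$. The injectivity radius of $h$ is half the least displacement of a nontrivial deck transformation, so it is $1$-Lipschitz, and $\inj(p_j)\ge\iota-11\rho\ge\iota/2$. Now \eqref{eq:room} gives
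\[
\ee^{n-3n_j}r_j=\ee^n\varepsilon_j\le10\,\ee^n\rho\le80\,r_j.
\]
Hence $n\le8n_j$, and $\delta(t)\le\frac1{n_j}+|\log\frac t{a_j}|\le C/n$.
\end{proof}

\section{Curvature estimate using a flat comparison metric}
\label{sec:curv}

In this section, $g(t)$ is a flow from Theorem \ref{thm:exist} on $\Mf=\D$ or $\C$, with $T>1$. Balls and areas refer to $g(1)$ unless marked otherwise. We write $\Sc=2\K$ and $\Box=\partial_t-\Delta_{g(t)}$. Recall that $\Box\Sc=\Sc^2$, and that for any smooth function $f$,
\begin{equation}
\label{eq:bochner}
\Box|\nabla f|^2=-2|\nabla^2f|^2+2\langle\nabla f,\nabla\Box f\rangle
\le-(\Delta f)^2+2\langle\nabla f,\nabla\Box f\rangle.
\end{equation}

\subsection{A Li--Yau estimate}

The Laplacian is conformally covariant, so a cut-off function made at time $1$ works at all times in $[\frac12,1]$. This lets us localise without any upper curvature bound.

\begin{lemma}
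\label{lem:mp}
Let $r\in[\frac12,1]$, $t_0\in[\frac12,\frac34]$ and $A>0$. Suppose that $X$ is smooth on $\B(x;r)\times[t_0,1]$ and that
\begin{equation}
\label{eq:X}
\Box X\le-\tfrac14X^2+2\sqrt X\,|\nabla X|\qquad\text{wherever }X\ge A.
\end{equation}
Then $X\le C(1+A)$ on $\B(x;\frac r2)\times[\frac{1+t_0}2,1]$.
\end{lemma}

\begin{proof}
Let $\phi=\xi(\dist_{g(1)}(x,\cdot)/r)^2$, where $\xi$ is smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. With respect to $g(1)$ we have $|\nabla\phi|^2\le C\phi$, and $\Delta\phi\ge-C$ in the barrier sense. The same holds for $g(t)$, because $g(t)$ is conformal to $g(1)$ and $g(t)\ge\frac12g(1)$.

Put $\tau=t-t_0$, and consider a positive maximum of $Y=\tau\phi X$. By Calabi's trick we may treat $\phi$ as smooth at this point. If $X<A$ there, then $Y\le A$. Otherwise we use $\phi\nabla X=-X\nabla\phi$ to obtain
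\[
0\le\Box Y\le\phi X+\tau\bigl(-\tfrac14\phi X^2+C\sqrt\phi\,X^{3/2}+CX\bigr).
\]
Dividing by $X$ gives $\frac14Y\le C+C\sqrt Y$, and so $Y\le C$.
\end{proof}

Topping and Yin \cite{TY20} had the idea of applying Li--Yau estimates to the logarithm of the conformal factor, and they used the quantity $F$ below. Their bound for $F$ comes from a special property of their initial metric. We show that the lower curvature bound supplies it for every flow.

\begin{lemma}
\label{lem:LY}
Suppose that $w_1\ge2$ is smooth on $\B(x;1)$ and that $-\Delta_{g(1)}w_1=\Sc_{g(1)}$. Define $w(t):=w_1+\log\frac{g(t)}{g(1)}$. Then
\[
|\nabla\log w|\le C\quad\text{and}\quad\Sc\le Cw^2
\qquad\text{on }\B(x;\tfrac14)\times[\tfrac78,1].
\]
\end{lemma}

\begin{proof}
The metric $\ee^{-w(t)}g(t)=\ee^{-w_1}g(1)$ is flat, so
\[
\partial_tw=-\Sc=\Delta w.
\]
For $t\in[\frac12,1]$, \eqref{eq:chen} gives $w\ge1$ and $\Sc\ge-2$. Put $f=\log w$ and $F=|\nabla f|^2$. Then $\Box f=F$ and $\Delta f=-\Sc/w-F\le2-F$. Wherever $F\ge4$, \eqref{eq:bochner} yields
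\[
\Box F\le-(F-2)^2+2\langle\nabla f,\nabla F\rangle\le-\tfrac14F^2+2\sqrt F\,|\nabla F|.
\]
By Lemma \ref{lem:mp}, $F\le C_1$ on $\B(x;\frac12)\times[\frac34,1]$, with $C_1$ universal.

Now let $P=\Sc+2|\nabla w|^2$, a variant of a quantity of Hamilton \cite{Ham88}. By \eqref{eq:bochner}, $\Box P\le-\Sc^2$. The function $Z=P/w^2=\Sc/w^2+2F$ satisfies
\begin{align*}
\Box Z&=w^{-2}\Box P+2FZ+4\langle\nabla f,\nabla Z\rangle\\
&\le-(Z-2F)^2+2FZ+4\sqrt F\,|\nabla Z|,
\end{align*}
where we used $w^{-2}\Sc^2=w^2(Z-2F)^2$ and $w\ge1$. This implies \eqref{eq:X} for $Z$ on $\B(x;\frac12)\times[\frac34,1]$, with $A=8C_1$. A second application of Lemma \ref{lem:mp} gives $\Sc/w^2\le Z\le C$.
\end{proof}

To choose $w_1$ well, we need a standard bound.

\begin{lemma}
\label{lem:torsion}
Let $U\subset\B(x;6)$ be a smooth domain, and let $\zeta$ solve $-\Delta_{g(1)}\zeta=1$ in $U$ with $\zeta=0$ on $\partial U$. Then $0\le\zeta\le C$.
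\end{lemma}

\begin{proof}
As $\Mf$ is noncompact, there is a point $p$ at distance $7$ from $x$. On $U$, the function $d=\dist(p,\cdot)$ satisfies $1\le d\le13$ and $\Delta d\le2$. Hence $\Delta\ee^{-3d}\ge3\ee^{-39}$, so $\zeta+\frac13\ee^{39-3d}$ is subharmonic. Apply the maximum principle.
\end{proof}

We now introduce the averaged curvature
\[
\Theta(x):=1+\frac1{\Vol\B(x;2)}\int_{\B(x;2)}|\K_{g(1)}|\dmu_{g(1)}.
\]

\begin{prop}[\textsf{Upper curvature bound}]
\label{prop:pointwise}
For every $x\in\Mf$,
\[
|\K_{g(t)}(x)|\le C\,\Theta(x)^2\qquad\text{whenever }1-\frac c{\Theta(x)}\le t\le1.
\]
\end{prop}

\begin{proof}
Choose a smooth domain $U$ with $\B(x;1)\subset U\subset\B(x;2)$, and take $\zeta$ from Lemma \ref{lem:torsion}. At time $1$, let $q$ solve $-\Delta q=\Sc+1\ge0$ in $U$ with $q=0$ on $\partial U$. Then $q\ge0$, and
\[
\int_Uq\dmu=\int_U\zeta\,(\Sc+1)\dmu\le C\,\Theta(x)\Vol\B(x;2).
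\]
Lemma \ref{lem:LY} applies to $w_1=q-\zeta+\max\zeta+2$. By its gradient bound, $w_1(x)$ is at most $C$ times the average of $w_1$ over $\B(x;\frac14)$. Hence $w_1(x)\le C\Theta(x)$.

For $t\in[\frac78,1]$ we have $\partial_t(1/w)=\Sc/w^2\le C$ at $x$, so
\[
\frac1{w(x,t)}\ge\frac1{w_1(x)}-C(1-t).
\]
For $c$ small and $1-t\le c/\Theta(x)$, this gives $w(x,t)\le C\Theta(x)$. The claim follows from $-2\le\Sc\le Cw^2$.
\end{proof}

\subsection{Bounding the curvature at earlier times}

The next inequality concerns a single metric. The point is that $\Lambda$ appears only to the first power.

\begin{lemma}
\label{lem:static}
Let a complete noncompact surface satisfy $-1\le\K\le\Lambda^2$, where $\Lambda\ge1$. Then every compactly supported Lipschitz function $\eta\ge0$ satisfies
\[
\int\eta\,\K\dmu\le8\Lambda\int\bigl(|\nabla\eta|+\eta\bigr)\dmu.
\]
\end{lemma}

\begin{proof}
Take geodesic polar coordinates $(\tau,\theta)$ about a point at distance more than $1$ from the support of $\eta$. Up to the cut distance $\ell(\theta)$, the area element is $J\,\df\tau\,\df\theta$, where $J>0$ and $J''=-\K J$. Fix $\theta$ and put $I=\int_0^\ell(|\eta'|+\eta)J\,\df\tau$. It suffices to prove that $\int_0^\ell\eta\K J\,\df\tau\le8\Lambda I$.

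For $\tau\ge1$ we have $J'\le J\coth\tau\le2J$. Integrating $(\eta J)'$ therefore gives $\eta J\le2I$ on $[0,\ell)$. If $\tau+\Lambda^{-1}\le\ell$, then $J''\le J$ implies
\[
0\le J(\tau+\Lambda^{-1})\le J(\tau)\cosh\Lambda^{-1}+J'(\tau)\sinh\Lambda^{-1}.
\]
Since $\coth\Lambda^{-1}\le2\Lambda$, we conclude that $|J'|\le2\Lambda J$ for $1\le\tau\le\ell-\Lambda^{-1}$.

Let $b=\max\{0,\ell-\Lambda^{-1}\}$ if $\ell<\infty$, and otherwise take $b$ beyond the support of $\eta$. Then
\[
\int_0^b\eta\K J\,\df\tau=\int_0^b\eta'J'\,\df\tau-\eta(b)J'(b)\le2\Lambda I+4\Lambda I.
\]
The integral from $b$ to $\ell$ is at most $\Lambda^{-1}\cdot\Lambda^2\cdot2I$.
\end{proof}

\begin{cor}
\label{cor:back}
If $|\K_{g(1)}|\le\Lambda^2$ on $\Mf$, where $\Lambda\ge1$, then $|\K_{g(t)}|\le C\Lambda^2$ on $\Mf$ for $1-c/\Lambda\le t\le1$.
\end{cor}

\begin{proof}
Use Lemma \ref{lem:static} with a $1$-Lipschitz function $\eta\le1$ that equals $1$ on $\B(x;2)$ and vanishes outside $\B(x;3)$. Since $|\K|\le\K+2$, we get $\Theta(x)\le C\Lambda$ for every $x$. Now apply Proposition \ref{prop:pointwise}.
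\end{proof}

This may be compared with Bamler's backward pseudolocality theorem \cite{Bam20} for compact flows in any dimension. In our setting no volume hypothesis is needed, and the time interval has length of order $\Lambda^{-1}$ rather than $\Lambda^{-2}$.

\section{Area estimates}
\label{sec:area}

The two lemmas of this section are variants of \cite[Lemmas 3.1 and 3.2]{TY24}. The second is proved by the comparison argument of \cite[Lemma 2.2]{PT23}. In cylindrical coordinates, the complete hyperbolic metric of an annulus $\Omega=\{0<s<\ell\}$ is
\begin{equation}
\label{eq:hyp}
H_\Omega=\frac{(\pi/\ell)^2}{\sin^2(\pi s/\ell)}\bigl(\df s^2+\df\theta^2\bigr).
\end{equation}

\begin{lemma}[\textsf{Gain of area}]
\label{lem:gain}
Let $g(t)=u(t)|\df z|^2$, $t\in[0,T)$, be a smooth Ricci flow on a neighbourhood of the closure of a round annulus $\Omega\Subset\C$. Then every measurable $\mathcal E\subset\Omega$ satisfies
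\[
\Vol_{g(t)}\mathcal E\le\Vol_{g(0)}\Omega+2t\Vol_{H_\Omega}\mathcal E.
\]
\end{lemma}

\begin{proof}
For $\varepsilon>0$, let $\bar u$ be the conformal factor of $2(t+\varepsilon)H_\Omega$. Both $u$ and $\bar u$ solve $\partial_tu=\Delta\log u$, and $q=\log(u/\bar u)$ tends to $-\infty$ at $\partial\Omega$, locally uniformly in $t$. For almost every $t$,
\[
\frac{\df}{\df t}\int_\Omega(u-\bar u)_+=\int_{\{q>0\}}\Delta q\le0.
\]
For the inequality, apply the divergence theorem on $\{q>\lambda\}$ for regular values $\lambda\searrow0$. Now integrate $u\le\bar u+(u-\bar u)_+$ over $\mathcal E$ and let $\varepsilon\searrow0$.
\end{proof}

\begin{lemma}[\textsf{Loss of area}]
\label{lem:loss}
Let $g(t)$ be a flow from Theorem \ref{thm:exist}, where $\Mf$ is $\C$ or a disc centred at $0$. If $\sigma>0$, $\D_{\ee^\sigma\rho}\Subset\Mf$ and $0\le t_1\le t_2<T$, then
\[
\Vol_{g(t_2)}\D_{\ee^\sigma\rho}\ge\Vol_{g(t_1)}\D_\rho-4\pi(t_2-t_1)\Bigl(1+\frac1\sigma\Bigr).
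\]
\end{lemma}

\begin{proof}
By continuity we may assume that $t_1>0$. We may also assume that the right-hand side is positive. If $\Mf$ is a disc, then the conformal factor of $g(t_1)$ has a positive lower bound, by Theorem \ref{thm:chen}. So in either case there is a smooth conformal metric $\tilde g_0$ on $\C$ that lies below $g(t_1)$ on $\Mf$, equals it on $\D_\rho$, and has area at most $\varepsilon$ outside $\D_\rho$.

Let $\tilde g(t)$ be the flow of $\tilde g_0$, and put $\tau=t_2-t_1$. By Theorem \ref{thm:exist}, $\tilde g(\tau)$ exists, lies below $g(t_2)$ on $\Mf$, and has total area at least $\Vol_{g(t_1)}\D_\rho-4\pi\tau$. Apply Lemma \ref{lem:gain} on the annuli $\{\rho<|z|<\rho'\}$, with $\mathcal E$ compact, and let $\rho'\to\infty$. By \eqref{eq:hyp},
\[
\Vol_{\tilde g(\tau)}\bigl(\C\setminus\D_{\ee^\sigma\rho}\bigr)
\le\varepsilon+2\tau\int_\sigma^\infty\frac{2\pi}{s^2}\,\df s=\varepsilon+\frac{4\pi\tau}\sigma.
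\]
Subtract, and let $\varepsilon\searrow0$.
\end{proof}

\section{Bursts of large curvature}
\label{sec:large}

We now prove Theorem \ref{thm:formula}. The statement is invariant under parabolic rescaling and under lifting to the universal cover. We may therefore take $t=1$ and adopt the setting of Section \ref{sec:curv}.

\subsection{Large curvature requires concentration}

\begin{prop}
\label{prop:upper}
We have $\Theta(x)\le CN(1)$ for every $x\in\Mf$.
\end{prop}

\begin{proof}
We may assume that $x=0$, and that $\Theta=\Theta(x)$ exceeds a large universal constant. Put $V=\Vol\B(x;6)$.

\medskip\noindent\textbf{Step 1: a disc of small area.}
Since $|\K|\le\K+2$, for $\rho\in[2,6]$ we have
\[
\int_{\B(x;\rho)}\K\dmu\ge\int_{\B(x;2)}|\K|\dmu-2V\ge c\,\Theta V.
\]
Apply Theorem \ref{thm:fiala} with some $b\in[5,6]$, and with $a\in[3,4]$ chosen so that $L(a)\le V$. This gives
\[
\int_a^b2\pi\chi(\B(x;\rho))\,\df\rho\ge(b-a)\,c\,\Theta V-V\ge(b-a)(c\,\Theta-1)V.
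\]
So some nonexceptional radius $\rho\in[3,6]$ has $2\pi\chi(\B(x;\rho))\ge(c\,\Theta-1)V>0$. A compact connected surface with nonempty boundary has $\chi\le1$, with equality only for the disc. Hence $\Omega:=\B(x;\rho)$ is simply connected, and $V\le C/\Theta$. Define
\[
m:=\frac1{20V}\ge c\,\Theta.
\]

\medskip\noindent\textbf{Step 2: a long neck.}
Let $\varphi:\D\to\Omega$ be a Riemann map with $\varphi(0)=x$. On $\Omega\setminus\{x\}$ we use the coordinates $(s,\theta)\mapsto\varphi(\ee^{-s+\mathrm i\theta})$, and we regard $x$ as the point $s=\infty$. Write
\[
g(t)=v(t)\bigl(\df s^2+\df\theta^2\bigr),\qquad\text{so that }\partial_tv=\Delta\log v.
\]
Let $d=\dist_{g(1)}(x,\cdot)$, and let $\bar d(s)$ be its mean over $\theta$. Then $\bar d\to\rho\ge3$ as $s\to0$, and $\bar d\to0$ as $s\to\infty$. Choose $s_*$ with $\bar d(s_*)=\frac32$. The Dirichlet energy of $d$ on $\Omega$ is conformally invariant and at most $V$, so
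\[
\bigl|\bar d(s)-\tfrac32\bigr|^2\le\frac{V|s-s_*|}{2\pi}\le\frac1{16}
\qquad\text{if }|s-s_*|\le4m.
\]
In particular, $s_*>4m$.

By Cauchy--Schwarz, every $s$-interval of length $m$ contains a value for which the circle $\{s=\mathrm{const}\}$ has $g(1)$-length at most $(2\pi V/m)^{1/2}$. This is at most $\frac14$, because $V$ is small. Choose such circles in $[s_*-4m,s_*-3m]$ and in $[s_*+3m,s_*+4m]$. On both of them, $1\le d\le2$.

These circles separate the neck
\[
\mathcal A:=\{|s-s_*|\le3m\}
\]
from $\partial\Omega$, where $d\ge3$, and from $x$. Consequently
\[
\B(x;1)\subset\{s>s_*\},\qquad\text{and}\qquad
\B(y;1)\subset\Omega\setminus\{x\}\quad\text{for all }y\in\mathcal A.
\]

The Green function of $U=\{s>s_*/2\}$ with pole $x$ is $\frac1{2\pi}(s-s_*/2)$. By Lemma \ref{lem:torsion},
\[
C\ge\zeta(x)=\frac1{2\pi}\int_U\Bigl(s-\frac{s_*}2\Bigr)\dmu\ge\frac{s_*}{4\pi}\Vol\B(x;1),
\]
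and so $s_*\le Cm$. For $y\in\mathcal A$, the function $s$ is positive and harmonic on $\B(y;1)$. Theorem \ref{thm:CY} gives $1/v(1)=|\nabla s|_{g(1)}^2\le Cs^2\le Cm^2$ on $\mathcal A$. By \eqref{eq:chen}, there is a universal $c_1>0$ with
\begin{equation}
\label{eq:neck}
v(t)\ge\frac{c_1t}{m^2}\qquad\text{on }\mathcal A,\text{ for all }t\in(0,1].
\end{equation}

\medskip\noindent\textbf{Step 3: back to time zero.}
In this step, integrals without a stated measure are taken with respect to $\df s\,\df\theta$. Put $q=\log\bigl(m^2v/(c_1t)\bigr)$. Then $\partial_tv=\Delta q$, and by \eqref{eq:neck},
\[
0\le q\le Cm\sqrt{v/t}\qquad\text{on }\mathcal A.
\]
Let $\phi(s)$ be the fourth power of a cut-off function that is supported in $\mathcal A$ and equals $1$ for $|s-s_*|\le2m$. We can arrange that $|\phi''|\le Cm^{-2}\sqrt\phi$. The weighted area $E(t)=\int\phi v$ satisfies
\begin{equation}
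\label{eq:E}
|E'(t)|=\Bigl|\int\phi''q\Bigr|\le\frac C{m\sqrt t}\int_{\mathcal A}\sqrt{\phi v}
\le\frac C{\sqrt{mt}}\sqrt{E(t)}.
\end{equation}
Since $E(1)\le V\le1/m$, integration gives $E(t)\le C/m$ for all $t\in[0,1]$.

Next let $\eta(s)$ increase smoothly from $0$ for $s\le s_*-m$ to $1$ for $s\ge s_*+m$, with $|\eta''|\le Cm^{-2}$. It defines a smooth, compactly supported function on $\Omega$. The conformal factor of $\varphi^*g(t)$ on $\D$ is $\ee^{2s}v$, so
\[
\frac{\df}{\df t}\int\eta\dmu_{g(t)}=\int\eta''\,(\log v+2s)=\int\eta''q-4\pi.
\]
As in \eqref{eq:E}, we have $|\int\eta''q|\le C(E/(mt))^{1/2}\le C/(m\sqrt t)$. We integrate over $(0,1]$ and use $\int\eta\dmu_{g(1)}\le V$ to get $|\int\eta\dmu_{g_0}-4\pi|\le C/m$. Together with $E(0)\le C/m$, this yields
\begin{equation}
\label{eq:areas}
4\pi-\frac Cm\le\Vol_{g_0}\{s>s_*+2m\}\le\Vol_{g_0}\{s>s_*-2m\}\le4\pi+\frac Cm.
\end{equation}

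Finally, we replace these two regions by round discs. Apply Koebe's quarter and growth theorems to $\Phi(z)=\varphi(\ee^{2m-s_*}z)$. With $r=\frac14|\Phi'(0)|$, they give
\[
\{s>s_*+2m\}\subset\D_{16\ee^{-4m}r}\subset\D_{\ee^{-m}r}\subset\D_r\subset\{s>s_*-2m\}\Subset\Mf.
\]
By \eqref{eq:areas}, the number $m/C$ is admissible at time $1$. Hence $N(1)\ge c\,\Theta$.
\end{proof}

\subsection{Concentration forces large curvature}

\begin{prop}[\textsf{Lower curvature bound}]
\label{prop:lower}
If $|\K_{g(1)}|\le\Lambda^2$ on $\Mf$, where $\Lambda\ge1$, then $N(1)\le C\Lambda$.
\end{prop}

\begin{proof}
Let $n$ be admissible at time $1$. We may assume that $n$ is large and that $\Pi$ is the identity. Use the coordinates $z=r\ee^{-s+\mathrm i\theta}$, and put $A(s,t)=\Vol_{g(t)}\D_{r\ee^{-s}}$. Thus
\begin{equation}
\label{eq:A0}
4\pi\ee^{-1/n}\le A(n,0)\le A(0,0)\le4\pi\ee^{1/n}.
\end{equation}
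We first show that little area is left at time $1$. This is a quantitative form of the potential argument of Topping and Yin \cite{TY17}, which draws on Guedj--Zeriahi \cite{GZ17} and Brezis--Merle \cite{BM91}.

\medskip\noindent\textbf{Claim.} There is a universal $C_2\ge1$ with $A(\frac n4,1)\le C_2/n$.

\medskip\noindent\emph{Proof of Claim.}
Let $\hat g(t)$ be the flow from Theorem \ref{thm:exist} on $\D_r$ that starts from the restriction of $g_0$. It exists for all time and lies above $g(t)$. Define $\hat A$ accordingly, and put $t_+=\ee^{2/n}\le2$.

Apply Lemma \ref{lem:gain} on $\{1<s<n\}$. By \eqref{eq:A0} and \eqref{eq:hyp}, the annulus $\{\frac n{10}\le s\le\frac n5\}$ has $\hat g(t)$-area at most $C/n$ for all $t\le t_+$. Averaging over $s$, we find $s_1\in[\frac n{10},\frac n5]$ with the following property. If we dilate $z$ so that $\{s=s_1\}$ is the unit circle, and write $\hat g(t)=u(t)|\df z|^2$, then
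\begin{equation}
\label{eq:circle}
\int_0^{t_+}\!\!\int_0^{2\pi}u(\ee^{\mathrm i\theta},t)\,\df\theta\,\df t\le\frac C{n^2}.
\end{equation}

On $\overline\D$ define $\Psi=\frac1{t_+}\int_0^{t_+}\log u(t)\,\df t$. By \eqref{eq:chen} and the flow equation,
\[
\Psi\ge\log u(t_+)-1,\qquad
-\Delta\Psi=\frac{u(0)-u(t_+)}{t_+}\le\frac{u(0)}{t_+}.
\]
We use Green's representation of $\Psi$ at a point $z\in\D_{1/2}$. The Poisson kernel there is at most $\frac3{2\pi}$. By Jensen's inequality and \eqref{eq:circle}, the boundary term is therefore at most $\log(C/n^2)$. The Green function is at most $\frac1{2\pi}\log\frac2{|z-y|}$. Hence
\[
\Psi(z)\le\log\frac C{n^2}+\int_\D\alpha\log\frac2{|z-y|}\,\df\nu(y),
\]
where $\nu$ is the area measure of $g_0$ on $\D$, normalised to have mass one, and
\[
\alpha=\frac{A(s_1,0)}{2\pi t_+}\le2\ee^{-1/n}\le2-\frac1n.
\]
We exponentiate, use Jensen's inequality again, and integrate over $z$:
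\[
\hat A(s_1+\log2,t_+)\le\frac C{n^2}\sup_{y\in\D}\int_{\D_{1/2}}\Bigl(\frac2{|z-y|}\Bigr)^\alpha\df^2z
\le\frac C{n^2}\cdot\frac{8\pi}{2-\alpha}\le\frac Cn.
\]
Finally, Lemma \ref{lem:loss} with $\sigma=1$ gives
\[
A(\tfrac n4,1)\le\hat A(s_1+\log2+1,1)\le\frac Cn+8\pi(t_+-1)\le\frac{C_2}n.
\]
This proves the Claim.

\medskip
Let $\eta$ equal $0$ for $s\le\frac n4$ and $1$ for $s\ge\frac n2$, and be linear in $s$ in between. Its Dirichlet energy is $8\pi/n$. Put $E(t)=\int\eta\dmu_{g(t)}$. By the Claim, $E(1)\le C_2/n$. By Lemma \ref{lem:loss} with $\sigma=\frac n2$, and \eqref{eq:A0},
\[
E(t)\ge A(\tfrac n2,t)\ge4\pi\Bigl(1-t-\frac3n\Bigr)\qquad\text{for }t\le1.
\]
So $E(t_-)\ge2C_2/n$ at the time $t_-=1-(C_2+3)/n\ge\frac12$.

Apply the mean value theorem between the last time in $[t_-,1]$ at which $E=2C_2/n$ and the time $1$. We find $t_*\in(t_-,1)$ with
\[
E(t_*)\le\frac{2C_2}n
\qquad\text{and}\qquad
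2\int\eta\,\K_{g(t_*)}\dmu_{g(t_*)}=-E'(t_*)\ge\frac{C_2}{C_2+3}\ge\frac14.
\]
Lemma \ref{lem:gain} on $\{0<s<n\}$ shows that $\{\frac n4\le s\le\frac n2\}$ has $g(t_*)$-area at most $C/n$. By Cauchy--Schwarz, $\int|\nabla\eta|\dmu\le C/n$ at time $t_*$.

If $1-t_*>c/\Lambda$, with $c$ from Corollary \ref{cor:back}, then $n\le C\Lambda$ because $1-t_*\le C/n$. Otherwise that corollary and \eqref{eq:chen} give $-1\le\K_{g(t_*)}\le C\Lambda^2$. Lemma \ref{lem:static} then yields $\frac18\le C\Lambda/n$, and again $n\le C\Lambda$.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:formula}}]
Propositions \ref{prop:pointwise} and \ref{prop:upper} give $|\K_{g(1)}|\le CN(1)^2$, which is the upper bound. The lower bound is trivial if the curvature of $g(1)$ is unbounded. Otherwise it is Proposition \ref{prop:lower} with $\Lambda^2=1+\sup|\K_{g(1)}|$.
\end{proof}

\section{Bursts of unbounded curvature}
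\label{sec:unbounded}

Fix a universal $n_*\ge2$ with $n_*^2\ge2C_0$. By Theorem \ref{thm:formula},
\begin{equation}
\label{eq:nstar}
N(t)\ge n_*\quad\Longrightarrow\quad
t\sup_\Mf|\K_{g(t)}|\ge\frac{N(t)^2}{2C_0}\ge1.
\end{equation}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:closed}}]
(i) By Theorem \ref{thm:formula}, the positive burst times are the zeros of $1/N$ in $(0,T)$, and $1/N$ is continuous by \eqref{eq:lip}. If $0\notin S(g)$, then by uniqueness the flow agrees for a short time with that of Hamilton and Shi. Its curvature is then uniformly bounded for small $t$. Hence $S(g)$ is closed.

(ii) Suppose first that $0\in S$. Let $S_0$ be a countable dense subset of $S\setminus\{0\}$, possibly empty. Apply Proposition \ref{prop:construction} to an enumeration of the pairs
\[
(a,k)\quad\text{and}\quad\bigl(\tfrac1k,n_*\bigr),\qquad a\in S_0,\quad k=1,2,\dots
\]
Since $S$ is closed, the zero set of $\delta$ is exactly $S\setminus\{0\}$. By Theorem \ref{thm:formula}, this is the set of positive burst times of the resulting flow. By \eqref{eq:nstar} we also have $\sup|\K_{g(1/k)}|\ge k$, so the argument in (i) shows that $0\in S(g)$. Thus $S(g)=S$.

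If $0\notin S$, take the flow just constructed for the closed set $\{0\}\cup(S+1)$, and replace it by $t\mapsto g(t+1)$.

(iii) The conclusion is unaffected by translation in time, so we may assume that $0\in S$. If $S$ is compact, then the $a_j$ above are bounded. By Proposition \ref{prop:construction}, there is $t_1>0$ such that every unit $H$-ball has $g_0$-area at most $2\pi t_1$. Move an arbitrary point to the origin by an isometry of $H$, and apply Theorem \ref{thm:TY} on $\D_{1/4}$, which lies in a unit $H$-ball. This shows that $g(t_1)\le Ct_1H$ throughout $\D$. Now apply Theorem \ref{thm:geom} to $t\mapsto g(t+t_1)$.
\end{proof}

\begin{proof}[Proof of \textbf{Corollary \ref{cor:rate}}]
We have $N(t_0)=\infty$, so \eqref{eq:lip} and \eqref{eq:formula} give
\[
1+t\sup_\Mf|\K_{g(t)}|\ge C_0^{-1}\Bigl|\log\frac t{t_0}\Bigr|^{-2}.
\]
Since $t\K_{g(t)}\ge-\frac12$, the claim follows when $|t-t_0|/t_0$ is small.
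\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:profile}}]
Apply Proposition \ref{prop:construction} to an enumeration of all rational pairs $(a,n)\in(0,\infty)\times[1,\infty)$ with $n\beta(a)\le n_*$. The Lipschitz condition on $\beta$ gives $\delta\ge\beta/n_*$, and density gives equality. Hence $n_*/\beta\le N\le C/\beta$. The upper bound now follows from \eqref{eq:formula}, and the lower bound from \eqref{eq:nstar}.
\end{proof}

\appendix
\section{\textsl{A priori} estimates}

We collect here the published estimates used above.

\begin{thm}[\textsc{Chen} {\cite[Corollary 2.3]{Che09}}]
\label{thm:chen}
A Ricci flow on a surface that is complete for $t\in(0,T)$ satisfies $\K_{g(t)}\ge-\frac1{2t}$. Consequently, by Yau's Schwarz lemma, $g(t)\ge2tH$ if the conformal class contains a complete hyperbolic metric $H$ (see \cite{GT11}).
\end{thm}

\begin{thm}[\textsc{Cheng--Yau} \cite{CY75}]
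\label{thm:CY}
On a complete surface with $\K\ge-1$, every positive harmonic function $f$ on $\B(y;1)$ satisfies $|\nabla f|(y)\le Cf(y)$.
\end{thm}

\begin{thm}[\textsc{Topping--Yin} {\cite{TY17}, as stated in \cite[Theorem 2.1]{TY24}}]
\label{thm:TY}
Let $u(t)|\df z|^2$, $t\in[0,T)$, be a smooth Ricci flow on $\D_{2r}$, not necessarily complete. If $t\in(0,T)$ and the initial area of $\D_{2r}$ is at most $2\pi t$, then $u(t)\le Cr^{-2}t$ on $\D_r$.
\end{thm}

The last result is the Gauss--Bonnet inequality for geodesic balls, valid beyond the cut locus. See also \cite{SST03,Cas06}.

\begin{thm}[\textsc{Fiala, Hartman} \cite{Har64}, \textsc{Shiohama--Tanaka}]
\label{thm:fiala}
Let $x$ be a point of a smooth, complete, noncompact surface. For every radius $\rho$ outside an exceptional null set, $\B(x;\rho)$ is the interior of a compact surface with piecewise smooth boundary, whose length we denote by $L(\rho)$. We have $\Vol\B(x;b)=\int_0^bL(\rho)\,\df\rho$, and for nonexceptional $a<b$,
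\[
L(b)-L(a)\le\int_a^b\Bigl(2\pi\chi(\B(x;\rho))-\int_{\B(x;\rho)}\K\dmu\Bigr)\df\rho.
\]
\end{thm}

\end{document}
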